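\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Li}{Li_2}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{^{\mathsf T}}
\newcommand{\cc}{\mathsf c}
\newcommand{\sg}{\mathsf g}
\newcommand{\st}{\mathsf t}
\newcommand{\sw}{\mathsf w}
\newcommand{\sS}{\mathsf s}
\title{Face determinants and Jones functions of knot triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}
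\begin{document}
\maketitle

\begin{abstract}
We identify the kernel and cokernel of the face matrix $C$ of an ordered ideal triangulation with homology groups relative to part of the boundary. We then show that every positive integer equals $|\det C|$ for some ordered geometric triangulation of a knot complement in $S^3$. This disproves the determinant-one conjecture of Ben Aribi, Guilloux and Wong. We also prove the Andersen--Kashaev volume conjecture, in its form for ideal triangulations, for every ordered geometric triangulation of a knot complement, with no FAMED hypothesis. The modulus of the partition function extends canonically to unordered triangulations. By Ge's existence theorem for geometric triangulations, the conjecture for this extension holds for every hyperbolic knot in $S^3$. Independence of the triangulation, and the existence of ordered geometric triangulations in general, are not proved.
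\end{abstract}

\section{Introduction}
The Teichm\"uller TQFT of Andersen and Kashaev \cite{AK} assigns an integral to an ordered triangulation with dihedral angles. Its integrand is governed by a face matrix $C$, whereas hyperbolic geometry is governed by the gluing matrices $A,B$. Kambampati \cite{Kam} proved that, for a knot exterior, these matrices define the same linear relation, and that $|\det B|=2|\det C|^2$.

Two problems are left open there. The first is the remaining part of Conjecture~4.1 of \cite{BGW}: for a geometric triangulation, a nonzero $\det C$ should be $\pm1$. The second concerns the Jones function in the Andersen--Kashaev volume conjecture. Its construction and asymptotics have required extra combinatorial conditions involving the meridian \cite{BW,Wong}.

We answer the first problem negatively. The determinant is the homology class of an annulus on the cusp, and it survives passage to suitable cyclic covers. Covers of knot exteriors in lens spaces then give knots in $S^3$ with any prescribed determinant. For the second problem we view the partition function as an integral attached to the Lagrangian subspace of the longitude. The Lagrangian of the meridian gives the Jones function, and no extra condition is needed.

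\subsection{Conventions and notation}
Let $\T$ be an ideal triangulation, with $N$ tetrahedra, of the interior of a compact oriented manifold $M$. It is \emph{ordered} if the vertices of each tetrahedron are numbered $0,1,2,3$ and all gluings preserve the order. Edges then point from lower to higher vertices. Face $k$ is opposite vertex $k$. The tetrahedron signs $\eps_i$ satisfy
\begin{equation}\eps_i(-1)^k=-\eps_{i'}(-1)^{k'}\label{eq:sign}\end{equation}
when face $k$ of tetrahedron $i$ is glued to face $k'$ of tetrahedron $i'$. Let $X_k$ be the $N\times2N$ matrix selecting face $k$ of each tetrahedron, and let $E=\diag(\eps_i)$. As in \cite{Kam}, put
\[
C=\binom{X_0-X_1+X_2}{X_2-X_3},\quad
\overline C=\binom{X_3-X_2+X_1}{X_1-X_0},\quad
D=\binom0E,\quad \Delta=\frac{E+I}2 .
\]
Kernels and cokernels of $C$, $\overline C$ and $B$ are taken over $\Z$. In the cell structure on $\partial M$ dual to the cusp triangulation, each end of an edge of $\T$ gives a $2$-cell. Let $\partial_+M$ be the union of the closed $2$-cells at the heads of edges.

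Now let $M$ be a knot exterior in $S^3$, with meridian $\mu$ and preferred longitude $\lambda$, both embedded normal curves. A \emph{marking} selects in each tetrahedron the pair of opposite edges carrying the shape $z$. The orientation then places $z'=1/(1-z)$ and $z''=1-1/z$. An order gives the marking $01|23$, and then $03|12$ carries $z'$ if $\eps=1$ and $z''$ if $\eps=-1$.

Write variations of $(\log z,\log z',\log z'')$ as $(t,s-t,-s)$. Let $U\subset\R^{2N}$ be the space of solutions $(t,s)$ of the homogeneous edge equations. Let $h_\gamma:U\to\R$ be the signed corner sum along a peripheral curve $\gamma$, and put $\Lambda_\gamma=\ker h_\gamma$. The gluing matrices, with $N-1$ edge rows and the unhalved longitude row, satisfy $\Lambda_\lambda=\{At=Bs\}$.

Put $\omega((t,s),(t',s'))=s\cdot t'-t\cdot s'$. By the Neumann--Zagier relations \cite[Section~4]{Neu}, $U$ is coisotropic of dimension $N+1$, the map $(h_\mu,h_\lambda):U\to\R^2$ is onto, and for one orientation of $\lambda$, which we fix,
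\begin{equation}
\omega(u,v)=\tfrac12\big(h_\lambda(u)h_\mu(v)-h_\mu(u)h_\lambda(v)\big)\qquad(u,v\in U).\label{eq:nz}
\end{equation}
In particular $\Lambda_\mu$ and $\Lambda_\lambda$ are rational Lagrangian subspaces.

Let $\mathscr A$ be the space of strict angle structures $\alpha$, with angles $(a,a',a'')$ at $(z,z',z'')$. Their angular holonomies are $\mu(\alpha)$ and $\lambda(\alpha)$. Differences of angle structures lie in $U$ through $(t,s)=(\delta a,-\delta a'')$. The triangulation is \emph{geometric} if positively oriented ideal tetrahedra realize the complete structure. Finally, $\hbar=(\mathsf b+\mathsf b^{-1})^{-2}$ with $0<\mathsf b\le1$, $\cc=1/(2\pi\sqrt\hbar)$, and $\doteq$ denotes equality up to a constant of modulus one.

\subsection{Main statements}
\begin{theorem}[Face homology]\label{thm:hom}
For every ordered ideal triangulation,
\[\ker C\cong H_2(M,\partial_+M;\Z),\qquad \coker C\cong H_1(M,\partial_+M;\Z).\]
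Suppose $H_1(M)=\Z$. If $\partial_+M$ has $\beta$ components and $H_1(\partial_+M)$ has image $d\Z$ in $H_1(M)$, then $\coker C\cong\Z^{\beta-1}\oplus\Z/d\Z$.
\end{theorem}

\begin{theorem}[Every determinant occurs]\label{thm:det}
For every integer $d\ge1$ there is a hyperbolic knot in $S^3$ whose complement has an ordered geometric triangulation with $|\det C|=d$.
\end{theorem}
By \cite[Theorem~1.4]{Kam}, these triangulations have $|\det B|=2d^2$. So both determinant assertions in Conjecture~4.1(2) of \cite{BGW} are false.

\begin{theorem}[Jones function and volume]\label{thm:jones}
Let $\T$ be an ordered ideal triangulation of a knot exterior in $S^3$ with $\mathscr A\ne\emptyset$. Let $\mathscr Z_\hbar(\T,\alpha)$ be its Andersen--Kashaev partition function.
\begin{enumerate}
\item There is a holomorphic function $J(\hbar,\cdot)$ on the strip $\R+i\mu(\mathscr A)$ such that, for all $\alpha\in\mathscr A$,
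\[
|\mathscr Z_\hbar(\T,\alpha)|=\left|\int_{\R+i\mu(\alpha)}J(\hbar,w)\,e^{w\lambda(\alpha)/4\pi\hbar}\,dw\right|.
\]
The integral converges absolutely.
\item If $\T$ is geometric, the strip contains $0$, and for some constant $c_\T>0$,
\[
|J(\hbar,0)|=(c_\T+o(1))\,\hbar^{-1/2}e^{-\Vol(M)/2\pi\hbar}\qquad(\hbar\to0).
\]
In particular $2\pi\hbar\log|J(\hbar,0)|\to-\Vol(M)$.
\end{enumerate}
\end{theorem}
These are parts (1) and (3) of Conjecture~1 of \cite{AK}, in the formulation used in \cite{Wong}, which asks for them on one triangulation of each knot.

\begin{theorem}[All hyperbolic knots]\label{thm:all}
For any ideal triangulation of a knot exterior in $S^3$, ordered or not, and any $\alpha\in\mathscr A$, formula \eqref{eq:ZNZ} defines a number $\mathscr Z^{\rm NZ}_\hbar(\T,\alpha)$ that depends on no auxiliary choice. It equals $|\mathscr Z_\hbar(\T,\alpha)|$ whenever $\T$ is ordered. Theorem~\ref{thm:jones} holds for $\mathscr Z^{\rm NZ}$ without the hypothesis that $\T$ is ordered. Consequently every hyperbolic knot in $S^3$ has a triangulation on which $\mathscr Z^{\rm NZ}$ satisfies both conclusions of that theorem.
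\end{theorem}
The last sentence uses Theorem~1.1 of Ge's preprint \cite{Ge}: every cusped finite-volume hyperbolic $3$-manifold has a geometric ideal triangulation. Nothing else here depends on that result.

\subsection{Relation to earlier work and proof structure}
Theorem~\ref{thm:hom} sharpens the cyclicity of the torsion of $\coker C$, proved in \cite{Kam}. The splitting of $\partial M$ defined by an order is due to Benedetti and Petronio, who studied torsion invariants of the resulting pair \cite{BP}. Nonunit determinants were observed in \cite{Kam} for some homology solid tori, which were not asserted to be knot exteriors in $S^3$.

Our examples use layered solid tori, as in \cite{GS}, and the Casson--Rivin method \cite{FG,LY}. Their choice was guided by the lens-space fillings of the three-chain link found by Martelli and Petronio \cite{MP}; we verify the filling directly. Passing from a lens-space filling to a knot in its universal cover is a classical device \cite{GW}.

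The conclusions of Theorem~\ref{thm:jones} were obtained for FAMED geometric triangulations by Ben Aribi and Wong \cite{BW}. Wong \cite{Wong} allowed singular $C$ and flat tetrahedra under additional longitude--meridian conditions, and noted that some ordered triangulations fail these. We remove those conditions, but we do not treat flat tetrahedra. The concavity argument in Section~\ref{sec:volume} is that of \cite{BGP,BW}.

Building state integrals from gluing data by symplectic reduction goes back to Dimofte \cite{Dim}. The closest precedent for Theorem~\ref{thm:all} is Wong's recent paper \cite{Wong2}. It proposes an unordered partition function for markings with $B$ invertible, identifies it with $\mathscr Z$ in the FAMED case, and remarks that the asymptotic arguments of \cite{BW} extend to it. We prove independence of the marking, agreement with $\mathscr Z$ on all ordered triangulations, and the asymptotics in the meridian variable. The agreement rests on the face--edge duality of \cite{Kam}.

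Section~\ref{sec:hom} proves Theorem~\ref{thm:hom}. Sections~\ref{sec:family}--\ref{sec:cover} prove Theorem~\ref{thm:det}. Sections~\ref{sec:lag}--\ref{sec:volume}, which can be read independently, prove Theorems~\ref{thm:jones} and~\ref{thm:all}.

\begin{example}[Determinant four]
Take five positive tetrahedra whose faces $0,1,2,3$ are labelled
\[
(f_0,e_2',f_3,e_0),\quad(e_0,f_3',e_2,f_0),\quad(e_1,e_2,e_2',e_1),\quad
(f_1,f_2,f_2',f_1),\quad(f_2,f_3,f_3',f_2').
\]
This is the triangulation $\T_{2,3}$ below. It is geometric, $|\det C|=4$, and it has a filling whose fundamental group is cyclic of order dividing $31$. The corresponding cover is a counterexample in $S^3$ with at most $155$ tetrahedra.
\end{example}

\section{The face matrix as a relative boundary map}\label{sec:hom}
Let $\Sigma$ be the spine dual to $\T$. Its vertices, edges and $2$-cells correspond to the tetrahedra, faces and edges of $\T$. Those of $\partial M$ correspond to corners of tetrahedra, corners of faces and ends of edges. Forgetting the corner or end gives a cellular map $\partial M\to\Sigma$ with mapping cylinder $M$.

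The subcomplex $\partial_+M$ contains corners $1,2,3$ of each tetrahedron, the middle and top corners of each face, and one end of each edge. Hence $C_*(\partial_+M)\to C_*(\Sigma)$ is onto. Its kernel $K_*$ satisfies $H_{q+1}(M,\partial_+M)\cong H_q(K_*)$, and $K_2=0$.

The group $K_1$ has one generator per face, namely the top corner minus the middle corner. By \eqref{eq:sign}, we can orient the dual edges so that face $k$ of tetrahedron $i$ has incidence $\eps_i(-1)^k$. Consider a chain with coefficients $x_0,\dots,x_3$ on the faces of a tetrahedron with corners $c_0,\dots,c_3$. Its boundary in that tetrahedron is
\begin{multline*}
\eps\big[x_0(c_3-c_2)-x_1(c_3-c_2)+x_2(c_3-c_1)-x_3(c_2-c_1)\big]\\
=(x_0-x_1+x_2)\,\eps(c_3-c_2)+(x_2-x_3)\,\eps(c_2-c_1).
\end{multline*}
The elements $\eps(c_3-c_2)$ and $\eps(c_2-c_1)$ form a basis of $K_0$. So the differential $K_1\to K_0$ is $C$, which gives the two isomorphisms. The last assertion of Theorem~\ref{thm:hom} follows from the exact sequence
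\[
H_1(\partial_+M)\to H_1(M)\to H_1(M,\partial_+M)\to\widetilde H_0(\partial_+M)\to0,
\]
whose last group is free of rank $\beta-1$.\qed

\section{A family of triangulations}\label{sec:family}
We specify an ordered tetrahedron by listing its faces $0,1,2,3$. Equal labels are glued. For $j,k\ge2$, the triangulation $\T_{j,k}$ consists of
\[
\begin{array}{ll}
P=(f_0,e_j',f_k,e_0),&L_m=(e_{m-1},e_m,e_m',e_{m-1}')\quad(2\le m\le j),\\
Q=(e_0,f_k',e_j,f_0),&L_m'=(f_{m-1},f_m,f_m',f_{m-1}')\quad(2\le m\le k),
\end{array}
\]
where $e_1'=e_1$ and $f_1'=f_1$. Every gluing pairs an even face with an odd one, so all tetrahedra can be taken positive. We call $(L_m)$ and $(L'_m)$ the two \emph{chains}.

Following the gluings around the edges gives $j+k$ edge classes
\[
w=w_1,\dots,w_{j-1},\qquad g=g_1,\dots,g_{k-1},\qquad y=w_j=g_k,\qquad x=w_{j+1}=g_{k+1},
\]
placed as follows:
\[
\begin{array}{c|ccc}
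&01,\,23&02,\,13&03,\,12\\\hline
P&y,\,y&w,\,g&x,\,y\\
Q&y,\,y&g,\,w&x,\,y\\
L_m&w,\,w&w_m,\,w_m&w_{m+1},\,w_{m-1}\\
L'_m&g,\,g&g_m,\,g_m&g_{m+1},\,g_{m-1}
\end{array}
\]
The four vertices of $P$ are identified, and every other vertex is an endpoint of $y$, $w$ or $g$. So there is one vertex. There are as many edges as tetrahedra, so its link is a torus. Call the manifold $M_{j,k}$.

We also allow $k=-2$. In that case omit the second chain, and glue the vertices $(2,3,0)$ of $Q$ to the vertices $(0,1,3)$ of $P$. This identifies $g$ with the reverse of $x$. Again there is one torus cusp, but $\T_{j,-2}$ is not ordered.

To order it, write $P=[v_0,v_1,v_2,v_3]$ and $Q=[v_1,v_2,v_3,v_4]$, and perform a $2$--$3$ move across $f_0=[v_1,v_2,v_3]$. The new tetrahedra $[v_0,v_1,v_2,v_4]$, $[v_0,v_2,v_3,v_4]$ and $[v_0,v_3,v_1,v_4]$, ordered as written, have face lists
\[
(e_j,p_2,p_1,e_0),\qquad(e_0,p_3,p_2,e_j'),\qquad(f,p_1,p_3,f).
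\]
Together with the first chain they form an ordered triangulation $\T'_j$ of $M_{j,-2}$.

\begin{lemma}\label{lem:det}
For $\T_{j,k}$ with $k\ge2$, and for $\T'_j$ with $k=-2$, one has $|\det C|=|j+k-1|$.
\end{lemma}
\begin{proof}
We compute $\coker C\tr$, which has the faces as generators and the rows of $C$ as relations. The first chain gives $e_m'=e_1$ and $e_m=me_1$, and the second gives the same relations for $f_m',f_m$. The rows of $P$ and $Q$ then give $e_0=kf_1$, $f_0=je_1$ and
\[(j-1)e_1+kf_1=0,\qquad je_1+(k-1)f_1=0.\]
The determinant of this system is $1-j-k$. For $\T'_j$ the six remaining rows give $p_2=e_1$, $p_3=f=-e_1$, $e_0=p_1=-2e_1$ and $(j-3)e_1=0$.
\end{proof}

\section{Volume maximization and geometricity}\label{sec:geo}
We use Theorem~1.3 of Luo and Yang \cite{LY}. Suppose a triangulation has a strict angle structure, and take a nonnegative angle structure of maximal volume. Then there are positive numbers $\ell_e$, indexed by the edges, with the following property. Call the three products $\ell_e\ell_{e'}$ over opposite edges of a tetrahedron its \emph{sides}. Each tetrahedron is of one of two kinds.
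\begin{itemize}
\item It is nondegenerate, and its angles are those opposite the corresponding sides in a Euclidean triangle.
\item It is flat, with angles $0,0,\pi$, and the side at $\pi$ is at least the sum of the other two.
\end{itemize}
If no tetrahedron is flat, the triangulation is geometric, by the Casson--Rivin theorem \cite[Theorem~1.2]{FG}.

\begin{proposition}\label{prop:geo}
$\T_{j,k}$ is geometric for all $j\ge2$, when $k\ge2$ or $k=-2$.
\end{proposition}
\begin{proof}
\emph{Angle equations.} Consider structures in which $P$ and $Q$ have the same angles $(a,b,c)$, in the order of the table. Write $(a_m,b_m,c_m)$ for the angles of $L_m$, and use primes for $L_m'$. Put $c_1=0$ and $c_{j+1}=2\pi-2b_j-c_{j-1}$. The equations at $w_2,\dots,w_{j-1}$ and the tetrahedral sums become
\begin{equation}
2b_m=2\pi-c_{m-1}-c_{m+1},\qquad 2a_m=c_{m-1}-2c_m+c_{m+1}\qquad(2\le m\le j).\label{eq:chain}
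\end{equation}
The equation at $w$ is $2\sum a_m+c_2+2b=2\pi$, that is,
\begin{equation}c_{j+1}-c_j=2\pi-2b.\label{eq:w}\end{equation}
The same equations hold in the second chain. The equation at $x$ is
\begin{equation}c_j+c_k'+2c=2\pi\quad(k\ge2),\qquad c_j=2a\quad(k=-2).\label{eq:x}\end{equation}
The equation at $y$ follows from the others.

For a strict solution take $a=c=\pi/4$ and $b=\pi/2$. Put $c_j=c_k'=3\pi/4$ if $k\ge2$, and $c_j=\pi/2$ if $k=-2$. At the lower indices of each chain take the values $\epsilon(m-1)^2$, with $\epsilon>0$ small.

Now take a volume maximizer, and scale so that $\ell_y=1$. Both $P$ and $Q$ have sides $(1,\ell_w\ell_g,\ell_x)$, so their angles agree and the equations above apply. By \eqref{eq:chain}, the sequence $c_m$ is convex and nondecreasing.

\emph{The inner tetrahedra.} Suppose $c_j=0$, so that the first chain is flat. If $k=-2$, then $a=0$ and $P,Q$ are flat. If $k\ge2$, then \eqref{eq:x} gives $c\ge\pi/2$. Also $a_j=\pi-b$ is $0$ or $\pi$, so $b=0$. Hence $c=\pi$ and $c_k'=0$. In both cases all tetrahedra are flat, which contradicts maximality.

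Thus $c_j>0$. If $c_2=0$, let $m$ be the last index with $c_m=0$. Then $L_m$ is flat and $a_m=c_{m+1}/2\in(0,\pi/2]$, which is impossible. So $c_m$ is strictly increasing, and $0<c_m<\pi$ for $2\le m<j$. These $L_m$ are nondegenerate. The same holds in the second chain.

Put $u_0=0$, $u_m=(\ell_{w_m}/\ell_w)e^{ic_m/2}$ for $1\le m\le j+1$, and $\kappa=u_2$. Then $u_1=1$ and $\Im\kappa>0$. If $L_m$ is nondegenerate, its triangle is similar to the one with vertices $0,1,u_m^2$. Hence $u_m^2-1$ has modulus $|u_{m-1}u_{m+1}|$ and argument $\pi-b_m$. By \eqref{eq:chain} this is the first identity in
\begin{equation}
u_{m-1}u_{m+1}=u_m^2-1,\qquad u_{m+1}=\kappa u_m-u_{m-1}.\label{eq:cheb}
\end{equation}
The second follows by induction, since subtracting consecutive instances of the first shows that $(u_{m+1}+u_{m-1})/u_m$ is constant. Both hold for $1\le m<j$, and also for $m=j$ if $L_j$ is nondegenerate.

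\emph{The outer tetrahedra.} Suppose $L_j$ is flat. Then $c_j=\pi$, $b_j=0$ and
\begin{equation}\ell_x\ell_{w_{j-1}}\ge1+\ell_w^2.\label{eq:flat}\end{equation}
Equations \eqref{eq:chain} and \eqref{eq:w} give $2b=\pi+c_{j-1}$. So $b\in[\pi/2,\pi)$ and $P$ is nondegenerate. If $k=-2$, then $a=\pi/2$ and so $c\le0$, a contradiction. Let $k\ge2$. Then $c_k'=\pi-2c\in(0,\pi)$, so $L_k'$ is nondegenerate. We bound both factors on the left of \eqref{eq:flat}.

First, \eqref{eq:cheb} at $m=j-1$ gives $u_j^2-\kappa u_ju_{j-1}+u_{j-1}^2=1$. Since $u_j^2=-\ell_w^{-2}$, this reads
\[\kappa=(1+\ell_w^2)\frac{u_j}{u_{j-1}}+\frac{u_{j-1}}{u_j}.\]
The ratio $u_j/u_{j-1}$ lies in the upper half-plane and has modulus $1/\ell_{w_{j-1}}$. So $\Im\kappa>0$ implies $\ell_{w_{j-1}}^2<1+\ell_w^2$.

Second, we claim that $\ell_x^2<1+\ell_w^2$. The sine law in $P$ gives
\[\ell_x=\frac{\sin c}{\sin a},\qquad\ell_w\ell_g=\frac{\sin(a+c)}{\sin a}.\]
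The claim is clear if $c\le a$, so assume $c>a$. The sine law in $L_k'$ gives $\ell_g^2=\sin a_k'/\sin(2c-a_k')$, an increasing function of $a_k'\in(0,2c)$. Moreover $2a_k'<c'_{k+1}-c_k'=2(a+c)$. Hence $\ell_g^2<\sin(a+c)/\sin(c-a)$, and
\[\ell_w^2>\frac{\sin(a+c)\sin(c-a)}{\sin^2a}=\ell_x^2-1.\]

The two bounds contradict \eqref{eq:flat}. So $L_j$ is nondegenerate, and by symmetry so is $L_k'$. Finally, \eqref{eq:x} puts $c$ or $a$ in $(0,\pi)$, so $P$ and $Q$ are nondegenerate.
\end{proof}

\begin{lemma}\label{lem:23}
$\T'_j$ is geometric for $j=4,5,6$.
\end{lemma}
\begin{proof}
In the geometric triangulation $\T_{j,-2}$, the bipyramid $P\cup Q$ has angles $a+c$, $a+c$ and $2b$ at the edges of $f_0$. If $b<\pi/2$, it is strictly convex and the $2$--$3$ move is geometric. Suppose instead that $\tau=\pi-b\le\pi/2$.

By \eqref{eq:w}, $\zeta=u_{j+1}/u_j=\ell_xe^{i\tau}$. The triangle of $P$ has sides $(1,\ell_w\ell_x,\ell_x)$ and can be placed with vertices $0,-1,\zeta$. Since $c_j=2a$, we get $u_j=\zeta/(1+\zeta)$. As $\Re\zeta\ge0$, this gives $|u_j|<1$. From \eqref{eq:cheb},
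\[
\frac{u_{j-1}}{u_j}=-\frac{2\zeta+1}{\zeta^3},\qquad\kappa=\zeta-2\zeta^{-2}-\zeta^{-3}.
\]
The first quantity has negative imaginary part, and it has an argument in $(\pi-3\tau,\pi-2\tau)$. Hence $\tau\in(\pi/3,\pi/2]$.

We claim that $\Re\kappa+\Im\kappa\ge2$. Put $r=1/|\zeta|$. On our interval, $\cos\tau+\sin\tau\ge1$, $\sin2\tau-\cos2\tau\ge1$ and $\sin3\tau-\cos3\tau\ge-1$. So for $r\le1$,
\[\Re\kappa+\Im\kappa\ge r^{-1}+2r^2-r^3=2+(1-r)^3(1+r)/r\ge2.\]
For $r>1$ we have $\Im\kappa>0$ and $\Re\kappa\ge-2\cos2\tau-\cos3\tau\ge2$. The last inequality holds because that function is concave on $[\pi/3,\pi/2]$ and equals $2$ at both ends.

The claim gives $|\kappa-\xi|\ge(2-\xi)/\sqrt2$ for every real $\xi<2$. By \eqref{eq:cheb}, $u_j$ is the Chebyshev polynomial $\prod_{m=1}^{j-1}(\kappa-2\cos(m\pi/j))$, whose value at $\kappa=2$ is $j$. Therefore $|u_j|\ge j\,2^{-(j-1)/2}>1$ for $j=4,5,6$. This contradicts $|u_j|<1$.
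\end{proof}

\section{Cyclic fillings and knots in the three-sphere}\label{sec:cover}
\begin{lemma}\label{lem:lens}
If $\gcd(2j-1,2k-1)=1$, then $H_1(M_{j,k})=\Z$. Moreover, some Dehn filling of $M_{j,k}$ has finite cyclic fundamental group, of order dividing $(2j+1)(2k+1)-4$.
\end{lemma}
\begin{proof}
Work in the universal cover $\mathbb H^3$, where a deck transformation is determined by the images of two distinct cusp points. The tetrahedra $P,Q$, glued along $e_0$ and $f_0$, lift to a strip of tetrahedra $[v_n,v_{n+1},v_{n+2},v_{n+3}]$, $n\in\Z$. Those with $n$ even are lifts of $P$. Let $\st$ be the deck transformation with $\st v_n=v_{n+2}$.

The first chain is the quotient, by translation, of the complex with vertex set $\Z$ and tetrahedra $[n,n+1,n+m,n+m+1]$, $2\le m\le j$. Its free faces are translates of $e_j'=[0,1,j+1]$ and $e_j=[-j,0,1]$. Lift this complex so that $[0,1,j+1]$ is the face $[v_0,v_2,v_3]$ of $P$, and let $\sw$ realize its translation. Going around the edge $[v_0,v_2]$ shows that $[-j,0,1]$ is the face $[v_{-1},v_0,v_2]$ of $Q$. Treating the second chain in the same way gives an element $\sg$, and
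\begin{align*}
(v_{-1},v_2,v_3)&=(\sw^{-j}v_0,\ \sw v_0,\ \sw^{j+1}v_0),\\
(v_0,v_3,v_4)&=(\sg^{-k}v_1,\ \sg v_1,\ \sg^{k+1}v_1).
\end{align*}
For $k=-2$ the second line holds with $\sg$ the face pairing $(v_3,v_4,v_1)\mapsto(v_0,v_1,v_3)$. The translates of the strip and the lifted chains under $\langle\st,\sw,\sg\rangle$ are closed under face adjacency. So these three elements generate $\pi_1M_{j,k}$.

Put $\sS=\st\sg^{-k-1}\st$. The formulas above give $\sS v_1=v_2$ and $\sS v_2=v_3$. Both $\st$ and $\sg^k\sw^j$ send $(v_{-1},v_2)$ to $(v_1,v_4)$. Both $\sS\st$ and $\sw^{j+1}$ send $(v_{-1},v_0)$ to $(v_2,v_3)$. Hence
\[\st=\sg^k\sw^j,\qquad\sw=\sS\sg^k.\]
In homology these relations give $(2j-1)[\sw]+(2k-1)[\sg]=0$. So $H_1$ is cyclic. It is infinite because the boundary is a torus. The abelianization $\phi:\pi_1\to\Z$ can be normalized by $\phi(\sw)=2k-1$ and $\phi(\sg)=1-2j$. Then $\phi(\sS)=2jk+k-1$.

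The element $\sigma=\sS\sg^{-1}\sS$ sends $v_2\mapsto v_3\mapsto v_1\mapsto v_2$, so it is peripheral. Also $\phi(\sigma)=(2j+1)(2k+1)-4\ne0$. Fill along the primitive peripheral class of which $\sigma$ is a power. In the filled manifold $\sg=\sS^2$, so $\sw$ and $\st$ are powers of $\sS$ as well. The fundamental group is therefore cyclic, and its order divides $\phi(\sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Choose
\[
(j,k)=\begin{cases}(d+3,\,-2),&d=1,2,3,\\(d/2,\,d/2+1),&d\ge4\text{ even},\\((d-1)/2,\,(d+3)/2),&d\ge5\text{ odd}.\end{cases}
\]
Then $j+k-1=d$ and $\gcd(2j-1,2k-1)=1$. Put $M=M_{j,k}$. By Lemma~\ref{lem:det}, Proposition~\ref{prop:geo} and Lemma~\ref{lem:23}, $M$ has an ordered geometric triangulation with $|\det C|=d$. By Theorem~\ref{thm:hom}, $\partial_+M$ is connected and $\phi(\pi_1\partial_+M)=d\Z$.

Let $r$ be the order of the cyclic group in Lemma~\ref{lem:lens}. Since $2d=(2j-1)+(2k-1)$, the number $2j-1$ is prime to $d$. Also
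\[(2j+1)(2k+1)-4\equiv-(2j-1)^2\pmod d.\]
Hence $\gcd(r,d)=1$.

The universal cover of the filled manifold is $S^3$, by the Poincar\'e conjecture. The preimage $\widetilde M$ of $M$ is the cover with group $\phi^{-1}(r\Z)$, and its complement consists of solid tori. Lift the ordered geometric triangulation to $\widetilde M$. Then $\partial_+\widetilde M$ is the preimage of $\partial_+M$, and it is connected because $\gcd(r,d)=1$. It meets every component of $\partial\widetilde M$, so $\widetilde M$ is a knot exterior in $S^3$.

The abelianization of $\pi_1\widetilde M$ is $\phi/r$. It maps $\pi_1\partial_+\widetilde M$ onto $(d\Z\cap r\Z)/r=d\Z$. By Theorem~\ref{thm:hom}, the lifted face matrix has cokernel $\Z/d\Z$.
\end{proof}

\section{Lagrangian integrals and the partition function}\label{sec:lag}
From now on $M$ is a knot exterior in $S^3$ and $\mathscr A\ne\emptyset$.

\subsection{The integral attached to a rational Lagrangian}
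For $v=(t_0,s_0)\in\R^{2N}$ and a Schwartz function $f$ on $\R^N$, put
\[(\rho(v)f)(t)=e^{-2\pi i\,s_0\cdot(t+t_0/2)}f(t+t_0).\]
Then $\rho(u)\rho(v)=e^{i\pi\omega(u,v)}\rho(u+v)$. Each symplectic matrix $g$ has a unitary metaplectic operator $\mathsf U_g$, unique up to phase. It preserves Schwartz space and satisfies $\mathsf U_g\rho(v)\mathsf U_g^{-1}=\rho(gv)$ \cite[Chapter~4]{Fol}.

For a rational Lagrangian $\Lambda$, choose $g\in Sp(2N,\Z)$ with $g\Lambda=\{t=0\}$, and define
\[I_\Lambda(f)=(\mathsf U_gf)(0).\]
Up to phase, the integral stabilizer of $\{t=0\}$ acts by $f(t)\mapsto e^{i\pi t\tr St}f(Lt)$, with $S$ symmetric and $L\in GL_N(\Z)$. So $I_\Lambda$ is well defined up to phase. It spans the space of $\rho(\Lambda)$-invariant tempered distributions, as one sees for $\Lambda=\{t=0\}$.

\begin{lemma}\label{lem:formula}
Write $\Lambda=\{(t,s):t\in W,\ s-Gt\in W^\perp\}$ with $G$ symmetric. Let $W_\Z=W\cap\Z^N$, and let $\Gamma\subset W_\Z$ be the projection of $\Lambda\cap\Z^{2N}$. If $dt$ gives $W/W_\Z$ volume one, then
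\[I_\Lambda(f)\doteq[W_\Z:\Gamma]^{-1/2}\int_We^{-i\pi t\tr Gt}f(t)\,dt.\]
\end{lemma}
\begin{proof}
Completing the square shows that the integral is $\rho(\Lambda)$-invariant, so only the constant is in question. After a change of variables in $GL_N(\Z)$, assume $W=\R^m\times0$. Take $g=g'\oplus I$ with $g'\in Sp(2m,\Z)$, and let $(A'\mid-B')$ be the first block row of $g'$. Then $B'$ is invertible and $\Gamma=B'^{\mathsf T}\Z^m$. The integral kernel of $\mathsf U_{g'}$ has constant modulus $|\det B'|^{-1/2}$ \cite[Chapter~4]{Fol}.
\end{proof}

\subsection{The unordered partition function}
Let $\Phi$ be Faddeev's quantum dilogarithm,
\[\Phi(z)=\exp\int_{\R+i0}\frac{e^{-2izu}\,du}{4u\sinh(\mathsf bu)\sinh(u/\mathsf b)},\qquad|\Im z|<\pi\cc.\]
For positive angles with sum $\pi$, put
\[\psi_{a,a',a''}(t)=e^{2\pi\cc a''t}\,\Phi\big(t+i\cc(\pi-a)\big).\]
This function decays like $e^{2\pi\cc a''t}$ at $-\infty$ and like $e^{-2\pi\cc a't}$ at $+\infty$, locally uniformly in the angles. It is holomorphic in a strip, so it is a Schwartz function. We need the inversion relation and the Fourier transform formula of \cite[Section~4 and the appendix]{AK}. In our notation they read
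\begin{equation}
\Phi(z)\Phi(-z)\doteq e^{i\pi z^2},\qquad
e^{i\pi x^2}\!\int_\R\psi_{a,a',a''}(t)e^{2\pi ixt}dt\doteq\psi_{a'',a,a'}(x).\label{eq:fourier}
\end{equation}
Given a marking, let $\Psi_\alpha(t)=\prod_n\psi_{a_n,a_n',a_n''}(t_n)$. Write $I_\gamma$ for $I_{\Lambda_\gamma}$, and define
\begin{equation}\mathscr Z^{\rm NZ}_\hbar(\T,\alpha)=|I_\lambda(\Psi_\alpha)|.\label{eq:ZNZ}\end{equation}

Moving the marking of one tetrahedron from $z$ to $z''$ changes its coordinates by $(t,s)\mapsto(-s,t-s)$, which lies in $SL_2(\Z)$. The unitary operator in \eqref{eq:fourier} conjugates $\rho(t,s)$ to $\rho(-s,t-s)$, so it is the metaplectic operator of this map. It carries the old $\Psi_\alpha$ to the new one, up to phase. Thus \eqref{eq:ZNZ} does not depend on the marking.

\subsection{Comparison with the Andersen--Kashaev integral}
Let $\T$ be ordered. Its partition function \cite{AK}, in the form given in \cite[Section~2]{BGP}, is the integral over $x\in\R^{2N}$ and $t\in\R^N$ of the product over tetrahedra of
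\[
\delta(x_0-x_1+x_2)\,\delta(x_2-x_3+t)\,e^{2\pi i\eps x_0t}\,
\frac{e^{2\pi\cc\alpha_{03}t}}{\Phi(t-i\eps\cc(\pi-a))^{\eps}}.
\]
Here $\alpha_{03}$ is the angle at edge $03$. Replace $t$ by $-\eps t$. If $\eps=-1$, the fraction becomes $\psi_{a,a',a''}(t)$. If $\eps=1$, inversion turns it into $e^{-i\pi t^2}\psi_{a,a',a''}(t)$, up to a constant phase. Hence
\begin{equation}
\mathscr Z_\hbar(\T,\alpha)\doteq\iint\delta(Cx-Dt)\,e^{-2\pi i\,t\tr X_0x-i\pi t\tr\Delta t}\,\Psi_\alpha(t)\,dx\,dt.\label{eq:AK}
\end{equation}

Choose unimodular $E_1,E_2$ with $E_1CE_2=\diag(S,0_n)$ and $S$ nonsingular. Then $d=|\det S|$ is the order of the torsion of $\coker C$. Let subscripts $1,2$ denote the two blocks of rows or columns, and put
\[
K_F=\binom{(X_0E_2)_2\tr}{(E_1D)_2},\qquad H=(X_0E_2)_1S^{-1}(E_1D)_1,\qquad G_F=H+H\tr+\Delta.
\]
We use the following results of \cite[Theorems~1.2 and~1.3, Section~7]{Kam}.
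\begin{enumerate}
\item[(K1)] $K_F$ has rank $2n$. With $W=\ker_\R K_F$, one has $\Lambda_\lambda=\{(t,s):t\in W,\ s-G_Ft\in W^\perp\}$.
\item[(K2)] $\ker B=X_0\ker C\oplus X_3\ker\overline C$.
\item[(K3)] For $\Gamma=\{t\in\Z^N:At\in B\Z^N\}$, one has $\Z^N/\Gamma\cong\coker C\oplus\coker\overline C$, and the two summands are isomorphic.
\end{enumerate}

\begin{proposition}\label{prop:compare}
If $\T$ is ordered, then $|\mathscr Z_\hbar(\T,\alpha)|=\mathscr Z^{\rm NZ}_\hbar(\T,\alpha)$.
\end{proposition}
\begin{proof}
Integrate over $x$ in \eqref{eq:AK}, using the coordinates $E_2^{-1}x$. The result is
\[d^{-1}\int\delta(K_Ft)\,e^{-i\pi t\tr G_Ft}\,\Psi_\alpha(t)\,dt.\]
The rows of $K_F$ generate $X_0\ker C+D\tr\ker C\tr$. A vector $(p,q)$ lies in $\ker C\tr$ exactly when the local values $(p,-p,p+q,-q)$ cancel across each gluing. By \eqref{eq:sign}, this means that the values $\eps(p,p,p+q,q)$ agree across each gluing. Such assignments are precisely the elements of $\ker\overline C$, and their last entry is $D\tr(p,q)$.

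By (K2), the rows of $K_F$ therefore generate the primitive lattice $\ker B$. So $\delta(K_Ft)\,dt$ is the measure on $W$ that gives $W/W_\Z$ volume one. By (K3), $[W_\Z:\Gamma]=d^2$. Now (K1) and Lemma~\ref{lem:formula} identify the integral with $I_\lambda(\Psi_\alpha)$, up to phase.
\end{proof}
The face determinant is thus absorbed by the lattice normalization, whatever its value.

\section{The Jones function}\label{sec:jones}
We prove Theorem~\ref{thm:jones}(1) for $\mathscr Z^{\rm NZ}$, without assuming an order. Choose $v_0\in\Lambda_\lambda$ with $h_\mu(v_0)=1$. There is a constant $\nu\ne0$, independent of $\hbar$, such that
\begin{equation}
I_\lambda(f)=\nu\cc\int_\R I_\mu\big(\rho(-\cc\xi v_0)f\big)\,d\xi\label{eq:average}
\end{equation}
for every Schwartz function $f$, and the integral converges absolutely.

To see this, choose real symplectic coordinates in which
\[\Lambda_\mu=\{t=0\},\qquad\Lambda_\mu\cap\Lambda_\lambda=\{t=0,\ s_N=0\},\qquad v_0=(e_N,0).\]
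After the corresponding metaplectic transformation, uniqueness of invariant distributions makes $I_\mu(f)$ a nonzero multiple of $f(0)$. It likewise makes $I_\lambda(f)$ a nonzero multiple of $\int f(\xi e_N)\,d\xi$. This proves \eqref{eq:average}.

Fix $\alpha_0\in\mathscr A$, and consider the convex tube
\[\mathcal D=\{v\in U\otimes\mathbb C:\alpha_0+\Im v\in\mathscr A\}.\]
For $v\in\mathcal D$, the formula for $\rho$ defines $\rho(-\cc v)\Psi_{\alpha_0}$. This is a Schwartz function depending holomorphically on $v$. Direct substitution gives
\[\rho(-i\cc\delta)\Psi_{\alpha_0}\doteq\Psi_{\alpha_0+\delta}\qquad(\delta\in U,\ \alpha_0+\delta\in\mathscr A).\]

Put $F(v)=I_\mu(\rho(-\cc v)\Psi_{\alpha_0})$. Note that $\pi\cc^2=1/4\pi\hbar$. For real $u\in\Lambda_\mu$, the invariance of $I_\mu$ and \eqref{eq:nz} give
\[F(v+u)=e^{-ih_\lambda(u)h_\mu(v)/8\pi\hbar}F(v).\]
So the holomorphic function $e^{ih_\lambda(v)h_\mu(v)/8\pi\hbar}F(v)$ has zero derivative along $\Lambda_\mu\otimes\mathbb C$. The fibres of $h_\mu$ in $\mathcal D$ are convex. Hence this function equals $J_0(h_\mu(v))$ for a holomorphic function $J_0$ of one variable. Define
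\[J(\hbar,w)=\nu\cc\,e^{-w\lambda(\alpha_0)/4\pi\hbar}\,J_0\big(w-i\mu(\alpha_0)\big).\]

Let $\alpha=\alpha_0+\delta$ and $\xi\in\R$. By \eqref{eq:nz}, $\omega(v_0,\delta)=-h_\lambda(\delta)/2$. Therefore, with phases independent of $\xi$,
\[
I_\mu\big(\rho(-\cc\xi v_0)\Psi_\alpha\big)\doteq e^{\xi h_\lambda(\delta)/8\pi\hbar}F(\xi v_0+i\delta)
\doteq e^{\xi h_\lambda(\delta)/4\pi\hbar}J_0\big(\xi+ih_\mu(\delta)\big).
\]
Here $h_\lambda(\delta)=\lambda(\alpha)-\lambda(\alpha_0)$, and similarly for $\mu$. With $w=\xi+i\mu(\alpha)$, we obtain
\begin{equation}
\nu\cc\,I_\mu\big(\rho(-\cc\xi v_0)\Psi_\alpha\big)\doteq J(\hbar,w)\,e^{w\lambda(\alpha)/4\pi\hbar}.\label{eq:J}
\end{equation}
Integrating over $\xi$ and using \eqref{eq:average} proves part (1).

\section{The volume limit}\label{sec:volume}
Let $\T$ be geometric, with complete shapes $z_n$ and angle structure $\alpha$. The logarithmic holonomy of an embedded essential normal curve on a Euclidean cusp is zero. So $\mu(\alpha)=0$, and \eqref{eq:J} gives
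\begin{equation}|J(\hbar,0)|=|\nu|\,\cc\,|I_\mu(\Psi_\alpha)|.\label{eq:J0}\end{equation}

We use the semiclassical estimates of \cite[Propositions~2.5 and~2.6]{BW}. As $\hbar\to0$, the function
\[\Phi(\cc y)\exp\Big(\frac{i}{2\pi\hbar}\Li(-e^y)\Big)\]
is uniformly bounded on each closed substrip of $|\Im y|<\pi$. It converges locally uniformly to a holomorphic function without zeros.

Write $\Lambda_\mu$ in terms of $W$ and $G$ as in Lemma~\ref{lem:formula}, and put $m=\dim W$. Substituting $t=\cc x$ shows that $I_\mu(\Psi_\alpha)$ is a fixed nonzero multiple of
\begin{equation}
\cc^m\int_We^{V(x)/2\pi\hbar}g_\hbar(x)\,dx,\qquad
V(x)=-\frac i2x\tr Gx+\sum_n\big(a_n''x_n-i\Li(e^{x_n-ia_n})\big).\label{eq:laplace}
\end{equation}
The functions $g_\hbar$ are uniformly bounded and converge locally uniformly to a continuous function $g$ without zeros.

Put $x_n^0=-\log|z_n|$. The real parts of the edge and meridian equations say that $(x^0,\log|z''|)\in\Lambda_\mu$. Thus $x^0\in W$ and $\log|z''|-Gx^0\in W^\perp$. Since $e^{x_n^0-ia_n}=1/z_n$,
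\[\partial_nV(x^0)=-i(Gx^0)_n+a_n''+i\log z_n''=i\big(\log|z''|-Gx^0\big)_n.\]
So $x^0$ is a critical point of $V|_W$. In terms of the Bloch--Wigner function $\mathrm D$,
\[\Re V(x^0)=\sum_n\big(\Im\Li(1/z_n)+a_n''\log|1/z_n|\big)=\sum_n\mathrm D(1/z_n)=-\Vol(M).\]

The Hessian of $\Re V$ on $\R^N$ is diagonal, with entries $\Im\big(1/(e^{ia_n-x_n}-1)\big)<0$. Hence for some $\eta>0$,
\[\Re V(x)-\Re V(x^0)\le-\eta\min\big(|x-x^0|,\,|x-x^0|^2\big)\qquad(x\in W).\]
Substitute $x=x^0+\sqrt\hbar\,u$ in \eqref{eq:laplace} and multiply by $e^{-V(x^0)/2\pi\hbar}$. The integrand is now bounded by a constant times $e^{-\eta\min(|u|,|u|^2)/2\pi}$. By dominated convergence the expression tends to
\[(2\pi)^{-m}g(x^0)\int_We^{V''(x^0)(u,u)/4\pi}\,du.\]
This Gaussian integral is nonzero, because its quadratic form has negative definite real part. If $m=0$, it is read as $1$. With \eqref{eq:J0}, this proves part (2) for $\mathscr Z^{\rm NZ}$.

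Proposition~\ref{prop:compare} now gives Theorem~\ref{thm:jones}. Together with the independence of the marking and Ge's theorem, it also gives Theorem~\ref{thm:all}.\qed

\section{Remaining questions}
For the partition function exactly as defined in \cite{AK}, Theorem~\ref{thm:jones} covers every knot that has an ordered geometric triangulation. We have not shown that every hyperbolic knot has one. This is why Theorem~\ref{thm:all} is stated for the unordered extension.

The original conjecture in \cite{AK} makes two further assertions: that $J$ is independent of the triangulation, and that $J(\hbar,0)$ can be recovered from H-triangulations. Neither is proved here.

Theorem~\ref{thm:det} determines all finite groups $\coker C$ for geometric knot triangulations: they are exactly the cyclic groups. We do not know which groups $\Z^n\oplus\Z/d\Z$ with $n\ge1$ occur.

\appendix
\section{AI tools and verification status}
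This paper was written by an AI system. No computer calculation enters the proofs, and they have not been independently checked. Theorems~\ref{thm:hom} and~\ref{thm:det} do not use the preprints \cite{Kam,Ge}. The proof of Proposition~\ref{prop:compare} relies on the results (K1)--(K3) of \cite{Kam}.

\begin{thebibliography}{99}
\bibitem{AK} J.~E. Andersen and R. Kashaev, \emph{A TQFT from quantum Teichm\"uller theory}, Comm. Math. Phys. 330 (2014).
\bibitem{BGP} F. Ben Aribi, F. Gu\'eritaud and E. Piguet-Nakazawa, \emph{Geometric triangulations and the Teichm\"uller TQFT volume conjecture for twist knots}, Quantum Topol. 14 (2023).
\bibitem{BGW} F. Ben Aribi, A. Guilloux and K.~H. Wong, \emph{FAMED by computer: proving the Andersen--Kashaev volume conjecture for 42,000 knots}, arXiv:2512.17437.
\bibitem{BW} F. Ben Aribi and K.~H. Wong, \emph{The Andersen--Kashaev volume conjecture for FAMED geometric triangulations}, arXiv:2410.10776.
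\bibitem{BP} R. Benedetti and C. Petronio, \emph{Torsion invariants of combed 3-manifolds with boundary pattern and Legendrian links}, arXiv:math/9809148.
\bibitem{Dim} T. Dimofte, \emph{Quantum Riemann surfaces in Chern--Simons theory}, Adv. Theor. Math. Phys. 17 (2013).
\bibitem{Fol} G.~B. Folland, \emph{Harmonic analysis in phase space}, Princeton University Press, 1989.
\bibitem{FG} D. Futer and F. Gu\'eritaud, \emph{From angled triangulations to hyperbolic structures}, Contemp. Math. 541 (2011).
\bibitem{Ge} H. Ge, \emph{Geometric ideal triangulations of hyperbolic 3-manifolds}, arXiv:2609.27635.
\bibitem{GW} F. Gonz\'alez-Acu\~na and W.~C. Whitten, \emph{Imbeddings of three-manifold groups}, Mem. Amer. Math. Soc. 99 (1992).
\bibitem{GS} F. Gu\'eritaud and S. Schleimer, \emph{Canonical triangulations of Dehn fillings}, Geom. Topol. 14 (2010).
\bibitem{Kam} S. Kambampati, \emph{Integral face--edge duality for knot triangulations}, arXiv:2610.04103.
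\bibitem{LY} F. Luo and T. Yang, \emph{Volume and rigidity of hyperbolic polyhedral 3-manifolds}, J. Topol. 11 (2018); arXiv:1404.5365.
\bibitem{MP} B. Martelli and C. Petronio, \emph{Dehn filling of the ``magic'' 3-manifold}, Comm. Anal. Geom. 14 (2006).
\bibitem{Neu} W.~D. Neumann, \emph{Combinatorics of triangulations and the Chern--Simons invariant for hyperbolic 3-manifolds}, in Topology '90, de Gruyter, 1992.
\bibitem{Wong} K.~H. Wong, \emph{Asymptotics aspects of Teichm\"uller TQFT for generalized FAMED semi-geometric triangulations}, arXiv:2512.23198.
\bibitem{Wong2} K.~H. Wong, \emph{On the Kashaev--Luo--Vartanov partition function for cusped 3-manifolds: asymptotics and a squared norm property}, arXiv:2609.33922.
\end{thebibliography}
\end{document}
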